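\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\mathtt a}
\newcommand{\lb}{\mathtt b}
\newcommand{\by}{\mathbf y}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\title[Fractal Weyl bounds of all orders]{Fractal Weyl bounds of all orders and an explicit spectral gap in obstacle scattering}
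\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number $N(r,\gamma)$ of resonances in $\{r\le\re\lambda\le r+1,\ \im\lambda\ge-\gamma\}$ for strictly convex obstacles in the plane. Our bounds read $N(r,\gamma)=O(r^{e_k(\gamma)+\eps})$, where $e_k$ is given by topological pressure and $2k$ is the order of a Schatten norm. The order $k=1$ holds for all obstacles satisfying the no-eclipse condition, and multiplies the gain obtained by Vacossin by at least six. If the unstable Jacobian is uniformly nonlinear, every order holds. There are then no high frequency resonances in an explicit strip, whose width is half the classical decay rate up to the pinching of the Lyapunov exponents. This applies to every configuration of disks whose centres are at least eight radii apart, and to all nearby obstacles.
\end{abstract}
\maketitle

\section{Introduction}
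\subsection{A family of fractal upper bounds}\mbox{}

\head{Scattering by convex obstacles.}
Consider three or more obstacles in $\R^2$, with disjoint closures and smooth boundaries of positive curvature. We always impose Ikawa's no-eclipse condition: the convex hull of any two obstacles is at positive distance from the others. Let $N(r,\gamma)$ be the number of resonances $\lambda$ of the exterior Dirichlet Laplacian with $r\le\re\lambda\le r+1$ and $\im\lambda\ge-\gamma$, counted with multiplicity.

The billiard map $F$ is hyperbolic on its trapped set $\T$, a Cantor set of dimension $2d_H$ with $0<d_H<1$. Let $\varphi_u$ be the logarithm of the unstable Jacobian, $t_{ret}$ the time between two reflections and $P$ the topological pressure on $\T$. Define $s(\gamma)$ and, for real $k>0$, the exponent $e_k(\gamma)$ by
\begin{equation}\label{eq:def}
P\big(\gamma t_{ret}-s(\gamma)\varphi_u\big)=0,\qquad e_k(\gamma)=s(k\gamma)-k\big(1-s(\gamma)\big).
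\end{equation}
Then $s(0)=d_H$ and $s(\gamma_{cl})=1$, where $\gamma_{cl}$ is the classical decay rate. Let $\lambda_-\le\lambda_+$ be the extreme Lyapunov exponents of the flow, that is, the extreme values of $\int\varphi_u/\int t_{ret}$ over invariant probability measures. By the variational principle, $s$ is convex with slopes in $[1/\lambda_+,1/\lambda_-]$.

\head{Fractal Weyl bounds.}
Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ} proved that $N(r,\gamma)=O(r^{d_H})$. Our starting point is the following improvement, in which $\lambda_{\max}$ is the largest Lyapunov exponent of $F$.

\begin{thm}[Vacossin \cite{Va23}]\label{thm:old}
For $\gamma<\gamma_{cl}/2$ and $\eps>0$, one has $N(r,\gamma)=O(r^{d_H-\sigma(\gamma)+\eps})$, where $\sigma(\gamma)=-P(2\gamma t_{ret}-\varphi_u)/(6\lambda_{\max})>0$.
\end{thm}

Our first result has the same hypotheses.

\begin{thm}\label{thm:all}
Let $\gamma,\eps>0$ and $0<k\le1$. There is $C$ such that, for all $r\ge1$,
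\begin{equation}\label{eq:bound}
N(r,\gamma)\le Cr^{e_k(\gamma)+\eps}.
\end{equation}
The order $k=2$ holds on average: $\sum_{j\in\N\cap[r,2r]}N(j,\gamma)\le Cr^{1+e_2(\gamma)+\eps}$.
\end{thm}

For $\gamma\le\gamma_{cl}/2$ we have $0\le P(2\gamma t_{ret}-\varphi_u)+(1-s(2\gamma))\lambda_{\max}$, hence $1-s(2\gamma)\ge6\sigma(\gamma)$. Since $2s(\gamma)\le d_H+s(2\gamma)$, it follows that
\[e_1(\gamma)\le d_H-6\sigma(\gamma),\qquad e_2(\gamma)\le d_H-12\sigma(\gamma).\]
Unless $s$ is affine on $[0,\gamma_{cl}]$, the inequality $e_1<d_H$ persists beyond $\gamma_{cl}/2$. The exponent $e_1$ vanishes at Ikawa's pressure bound $\gamma_I$, given by $s(\gamma_I)=1/2$.

Our principal result reaches all orders, for every $r$. It uses a hypothesis on the classical dynamics. Two nearby points $\rho,\rho'\in\T$ are opposite vertices of a quadrilateral bounded by stable and unstable curves. Let $\rho_1,\rho_2$ be its other vertices and $\mathfrak a(\rho,\rho')$ its symplectic area, and put
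\[\Delta(\rho,\rho')=\sum_{j\in\mathbb Z}\big(\varphi_u(F^j\rho)-\varphi_u(F^j\rho_1)-\varphi_u(F^j\rho_2)+\varphi_u(F^j\rho')\big).\]

\begin{defi}\label{def:NL}
The map $F$ is \emph{uniformly nonlinear} if there is $\varsigma\ge0$ such that $|\Delta|\asymp\mathfrak a|\log\mathfrak a|^{\varsigma}$ for all sufficiently close $\rho,\rho'\in\T$ with $\mathfrak a\neq0$.
\end{defi}

\begin{thm}\label{thm:NL}
If the billiard map is uniformly nonlinear, then \eqref{eq:bound} holds for every $k>0$. In particular, $N(r,\gamma)=0$ for all large $r$ whenever $\gamma<\gamma_*$, where $\gamma_*$ solves $s(\gamma_*)+\gamma_*/\lambda_-=1$. One has
\begin{equation}\label{eq:gap}
\frac{\lambda_-}{\lambda_-+\lambda_+}\,\gamma_{cl}\ \le\ \gamma_*\ \le\ \frac{\gamma_{cl}}2 .
\end{equation}
\end{thm}

\begin{thm}\label{thm:disks}
Suppose that the obstacles are disks, and that the distances between their centres are at least $8$ times the largest radius. Then the billiard map is uniformly nonlinear. The same holds for all smooth obstacles which are sufficiently $C^4$-close to these.
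\end{thm}

\begin{rem}
The analogue of the Jakobson--Naud conjecture \cite{JN}, recalled in \cite{Va23}, predicts that $N(r,\gamma)=0$ for large $r$ and all $\gamma<\gamma_{cl}/2$. Theorem \ref{thm:NL} falls short of it in two respects. It assumes nonlinearity, which we verify only in the cases of Theorem \ref{thm:disks}, and it leaves open the interval $[\gamma_*,\gamma_{cl}/2)$.

To see the size of this interval, take three unit disks on an equilateral triangle of side $D\to\infty$. Then $t_{ret}=D+O(1)$, and $\varphi_u$ is cohomologous to $\log(2D/\cos\phi)+o(1)$, where the angle of incidence $\phi$ is $0$ or $\pi/6$. Hence $D\gamma-\frac12\log(2D)$ converges, with limits about $-0.658$ for $\gamma_I$, $-0.329$ for $\gamma_*$ and $-0.312$ for $\gamma_{cl}/2$.
\end{rem}

\head{Related results.}
For planar obstacles, the gap $\gamma_I$ is due to Ikawa \cite{Ik} when it is positive, and was slightly enlarged by Petkov and Stoyanov \cite{PS}. Vacossin \cite{Va22} proved that there is always a gap, of unspecified width.

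On convex cocompact hyperbolic surfaces, \eqref{eq:def} becomes $e_k(\gamma)=d_H-k(\gamma_{cl}-2\gamma)$. There, after a first improvement by Naud \cite{Na}, Dyatlov \cite{Dy} obtained the order $k=1$; see \cite{DJ17} for baker's maps. Cunningham \cite{Cu} improved this near the gap of Bourgain and Dyatlov \cite{BD}. Soares obtained $k=2$ on average \cite{So25} and, for every $r$, an order $k\in(1,3/2]$ depending on a Fourier decay exponent \cite{So26}. Cohen and Dyatlov \cite{CD} found explicit gaps for $d_H$ near $1/2$, using a nonlinearity condition on the phase of the fractal uncertainty principle. Definition \ref{def:NL} is a dynamical relative of their condition. The function $\Delta$ also governs Leclerc's work on Fourier decay \cite{Le}.

\subsection{Statement of the main theorem}\label{sec:main}
We work with open quantum maps in the sense of \cite{NSZ} and \cite[\S1.2]{Va23}. Thus $F$ is a smooth symplectomorphism between open subsets of a finite union of copies of $T^*\R$. Its trapped set $\T$ is compact, totally disconnected and hyperbolic. We assume that $\T$ is infinite and that $F$ is mixing on it, so that $0<d_H<1$. The function $t_{ret}$ is smooth and positive near $\T$.

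Let $M(z)=M(z;h)$ be trace class and holomorphic in $\{|\re z|,|\im z|<R\}$. We assume that, uniformly in $z$ and up to $O(h^{N_0})$ in norm, $M(z)$ is a compactly microlocalized Fourier integral operator associated with $F$. Its symbol belongs to $S_{0^+}$ (it is bounded, and each derivative is $O(h^{-\eps})$ for every $\eps>0$). In a fixed neighbourhood of $\T$, its amplitude has modulus $e^{-t_{ret}\im z}+O(h^{1-\eps})$. Let $\mathfrak n(h,\gamma)$ be the number of zeros of $\det(1-M(z))$ in $\{|\re z|\le1,\ -\gamma\le\im z\le0\}$.

\begin{thm}\label{thm:main}
Let $\gamma,k,\eps>0$, and let $R$ and then $N_0$ be large enough. If $k\le1$, or if $F$ is uniformly nonlinear, then $\mathfrak n(h,\gamma)=O(h^{-e_k(\gamma)-\eps})$ as $h\to0$. In all cases, $\sum_{j\in\N\cap[r,2r]}\mathfrak n(1/j,\gamma)=O(r^{1+e_2(\gamma)+\eps})$ as $r\to\infty$.
\end{thm}

\head{Sketch of proof.}
We follow each trajectory until its unstable Jacobian reaches $1/h$. The propagator along it then has almost rank one, and the problem reduces to the Schatten norms of an oscillatory kernel between two Cantor sets. Such stopping times are used for Schottky groups in \cite{BD,DZ,So25}, and our average at order $2$ is modelled on \cite{So25}.

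The kernel factors into blocks of lower frequency, as in the fast Fourier transform argument of Dyatlov and Jin \cite{DJ17}. Suppose that its Schatten norm decays more slowly than expected. We show that the product of two blocks then decays strictly faster, on average over the frequency. The frequency of a block is set by the unstable Jacobian of the trajectory leading to it. By nonlinearity, very few trajectories meet exceptional frequencies at all scales. So the faster decay holds at every frequency, which is a contradiction. The passage from most parameters to all of them is inspired by \cite{NPS,HS}. To carry it out, we combine Dolgopyat's method \cite{Do,DJ18} with Tao's entropy decrement argument \cite{Ta}.

\head{Plan of the paper.}
Section \ref{sec:dyn} describes the dynamics. Section \ref{sec:red} derives Theorem \ref{thm:main} from Proposition \ref{prop:key}, which is proved in Sections \ref{sec:equi} and \ref{sec:key}. Section \ref{sec:obs} returns to obstacles.

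\head{Notations.}
The constants $C$, $c>0$ and $\theta\in(0,1)$ may change from line to line, and $f\asymp g$ means $C^{-1}g\le f\le Cg$. We write $\cN(K)=\tr(K^*K)^k$. For $k\geq1$, $\cN^{1/2k}$ is a norm \cite{Si}.

\section{Dynamical preliminaries}\label{sec:dyn}
\subsection{Coding}
This subsection collects standard consequences of hyperbolicity and bounded distortion \cite{Bo,KH}. The map $F|_\T$ is conjugate to a mixing subshift of finite type. Its letters $\la$ label a partition of $\T$ into compact sets $\T_\la$, which can be taken arbitrarily small. Words are admissible unless stated otherwise. We denote by $\Sigma^-$ the set of left infinite words $y$ (\emph{pasts}) and by $\Sigma^+$ the set of right infinite words $x$ (\emph{futures}). The cylinder $[w]$ consists of the pasts ending with $w$, or of the futures beginning with $w$.

Take affine symplectic coordinates $(q,p)$ centred at a point of $\T_\la$, at which $\partial_p$ is stable and $\partial_q$ is unstable and of norm one for an adapted metric. If the partition is fine, there is a small interval $\mathsf I$ with the following properties. Each $\T_\la$ lies in its square $\mathsf I^2$. For each word $\la\lb$, the map $F$ reads
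\[(\partial_p\psi_{\la\lb}(q,p),p)\longmapsto(q,\partial_q\psi_{\la\lb}(q,p)),\qquad(q,p)\in\mathsf I^2,\]
where $(\partial_p\psi_{\la\lb},\partial_q\psi_{\la\lb})$ contracts $\mathsf I^2$, for the sup norm, into a compact subset of itself. Different squares may overlap. By the contraction principle in $\ell^\infty$, there is a unique orbit which follows a word $w$ with given initial $p$ and final $q$. Its derivatives in $(q,p)$ are bounded uniformly in $w$. We denote by $\psi_w(q,p)$ the corresponding generating function.

A past $y$ determines an unstable leaf $\{p=U_y'(q)\}$ in the square of its last letter. A future $x$ determines a stable leaf $\{q=V_x'(p)\}$ in the square of its first letter. These leaves are bounded in $C^\infty$. Each unstable leaf has a coordinate $X_y$, with range $[0,1]$, in which the dynamics is affine. Its density is proportional to $\prod_{j\ge1}J^u(F^{-j}\rho_0)/J^u(F^{-j}\rho)$, where $J^u$ is the Jacobian along the leaves. Thus $F^{-1}$ maps the leaf of $y\la$ into that of $y$ with slope $\pm e^{-\varphi(y\la)}$. The function $\varphi$ is positive, H\"older continuous and cohomologous to $\varphi_u$. Put
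\[\ell(y;w)=\sum_{j=1}^{|w|}\varphi(yw_1\dots w_j),\qquad J_w=\min_ye^{\ell(y;w)}.\]
Then $e^{\ell(y;w)}\asymp J_w\asymp|\partial_q\partial_p\psi_w|^{-1}$ and $J_{ww'}\asymp J_wJ_{w'}$. Let $d(x,x')=1/J_w$, where $w$ is the longest common prefix, and define $d(y,y')$ by the longest common suffix.

We write $X_y(x)$ for the coordinate of the point with itinerary $yx$. Then
\begin{equation}\label{eq:affine}
X_y(wx)=\pm e^{-\ell(y;w)}X_{yw}(x)+\text{const}(y,w),\qquad|X_y(x)-X_y(x')|\asymp d(x,x').
\end{equation}
If $y,y'$ share their last $j\ge1$ letters, then
\begin{equation}\label{eq:holder}
|X_y(x)-X_{y'}(x)|+|\ell(y;w)-\ell(y';w)|\le C\theta^j .
\end{equation}
Stable leaves carry coordinates $Y_x(y)$ with the symmetric properties. Their contraction along $w$ is again $\asymp J_w^{-1}$, because $F$ preserves area.

For an integer $t\ge0$, called a \emph{level}, let $x|_t$ be the shortest nonempty prefix $w$ of $x$ with $J_w\ge e^t$. Define the suffix $y|_t$ in the same way. These words form sets $\W_t^+$ and $\W_t^-$, whose cylinders partition $\Sigma^+$ and $\Sigma^-$. We choose base points $\bar w\in[w]$ by completing $w$ with an infinite word which depends only on the adjacent letter of $w$.

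\subsection{Two phase functions}
\begin{lem}\label{lem:area}
Let $y_0wx_0$ be admissible with $w$ nonempty, and put $X=X_{y_0w}$, $Y=Y_{wx_0}$. There is $c_w$, with $|c_w|\asymp J_w^{-1}$, such that the quadrilateral with vertices $ywx$, $ywx'$, $y'wx'$, $y'wx$ has signed area
\[c_w\Big(\big(X(x)-X(x')\big)\big(Y(y)-Y(y')\big)+O(\theta^{|w|})\Big).\]
The modulus of this area is $\asymp J_w^{-1}d(x,x')d(y,y')$.
\end{lem}
\begin{proof}
The area is invariant under $F$. We compute it at a time which splits $w$ into two words of Jacobian $\asymp\varrho^{-1}$, where $\varrho=J_w^{-1/2}$. At this time the quadrilateral lies within $O(\varrho)$ of the point $\rho_0$ coded by $y_0wx_0$. In that ball the directions of the leaves vary by $O(\varrho^c)$. So the point coded by $ywx$ is
\[\rho_0+(X(x)-X(x_0))e_u+(Y(y)-Y(y_0))e_s+O(\varrho^{1+c}),\]
where $e_u,e_s$ are unstable and stable vectors of length $\asymp\varrho$. The sides are straight up to the same error, which gives the formula. For the last claim, apply it to the longest central word common to the four points. When that word has bounded length, use compactness and the disjointness of distinct leaves instead.
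\end{proof}

For a function $\Theta(y,x)$, put $\square\Theta(y,y';x,x')=\Theta(y,x)-\Theta(y,x')-\Theta(y',x)+\Theta(y',x')$. Let $yx$ be admissible, with $y\in[\la]$ and $x\in[\lb]$. The function
\begin{equation}\label{eq:phase}
(q',p',q,p)\longmapsto U_y(q')-q'p'+\psi_{\la\lb}(q,p')-qp+V_x(p)
\end{equation}
has a unique critical point, which is uniformly nondegenerate. Let $\Phi(y,x)$ be the critical value. By Stokes' formula, $\square\Phi$ is, up to orientation, the signed area in Lemma \ref{lem:area} on each product $[\la]\times[\lb]$.

Next, choose a past $y^*$ which can precede $x$ and depends only on $\lb$. Put
\[\Psi(y,x)=\lim_{j\to\infty}\big(\ell(y;x_1\dots x_j)-\ell(y^*;x_1\dots x_j)\big).\]
With $\ell_*(v)=\ell(y^*;v)$, we have
\begin{equation}\label{eq:Psi}
\ell(y;v)=\Psi(y,\bar v)+\ell_*(v)+O(\theta^{|v|}).
\end{equation}
Coboundaries do not contribute to $\Delta$, so $\square\Psi=\Delta$ on $[\la]\times[\lb]$. By Lemma \ref{lem:area} and invariance under $F$, uniform nonlinearity means that
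\begin{equation}\label{eq:NL}
|\square\Psi|\asymp|w|^\varsigma J_w^{-1}
\end{equation}
whenever the longest central word $w$ common to the four points is finite and long enough.

\subsection{Gibbs measures}
Fix $\gamma>0$ and let $\mu$ be the equilibrium state of $\gamma t_{ret}-s(\gamma)\varphi_u$, viewed on $\Sigma^\pm$. If $T_w$ is the sum of $t_{ret}$ along an orbit following $w$, then
\[\mu[w]\asymp e^{\gamma T_w}J_w^{-s(\gamma)},\qquad\mu[ww']\asymp\mu[w]\mu[w'].\]
The same estimate with $k\gamma$ in place of $\gamma$ gives
\begin{equation}\label{eq:kappa}
\sum_{w\in\W_t^\pm}\mu[w]^k\asymp e^{-\kappa t},\qquad\kappa=ks(\gamma)-s(k\gamma),\qquad e_k(\gamma)=k(2s(\gamma)-1)-\kappa .
\end{equation}
Likewise $\#\W_t^\pm\asymp e^{d_Ht}$. We fix $\alpha\in(d_H,1)$, so that $\sum_wJ_w^{-\alpha}<\infty$. If $g$ is a Banach space valued function on $\Sigma^\pm$ with $\alpha$-H\"older norm at most $1$, then telescoping its values at base points gives
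\begin{equation}\label{eq:expand}
g=\sum_wg_w\one_{[w]},\qquad\|g_w\|\le CJ_w^{-\alpha}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:red}
Put $n=\lfloor\log(1/h)\rfloor$. Let $\nu^\pm$ be measures on $\Sigma^\pm$ such that
\begin{equation}\label{eq:nu}
\nu^\pm[w]\le C\mu[w]\quad\text{for }w\in\W_n^\pm .
\end{equation}
Let $\mathcal K_h:L^2(\nu^-)\to L^2(\nu^+)$ have kernel $e^{i\Phi(y,x)/h}$ on admissible pairs and $0$ elsewhere.

\begin{prop}\label{prop:key}
If $F$ is uniformly nonlinear, $k>1$ and $\eps>0$, then $\cN(\mathcal K_h)=O(h^{\kappa-\eps})$.
\end{prop}

We deduce Theorem \ref{thm:main} from this proposition. A term is \emph{negligible} if its norm is $O(h^N)$, uniformly in $z$, where $N$ can be made arbitrarily large by increasing $N_0$.

\subsection{Stopping at the Ehrenfest time}
Choose cutoffs $\chi_\la,\chi'_\la$ with values in $[0,1]$, such that $\chi_\la=1$ near $\T_\la$ and $\chi'_\la=1$ near $\supp\chi_\la$. We take the supports of the $\chi'_\la$ disjoint, contained in the squares, and so small that $F(\supp\chi'_\la)$ meets $\supp\chi'_\lb$ only if $\la\lb$ is admissible. Let $A_\la,A'_\la$ be their quantizations and $A_\infty=1-\sum A_\la$. For an arbitrary sequence $w=w_1\dots w_j$ of letters and symbols $\infty$, put $M_w=MA_{w_j}\cdots MA_{w_1}$.

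Starting from the empty sequence, extend $w$ in all possible ways until either $w\in\W_n^+$, or $w$ is not admissible and has length at least $T$. Here $T$ is a large constant. This gives a tree with $O(h^{-1})$ vertices. They satisfy $\|M_w\|=O(h^{-C})$ with $C$ independent of $N_0$, since $\infty$ occurs at most $T$ times. Let $\mathcal M$ be the sum of the $M_w$ over the leaves. Telescoping gives
\[1-\mathcal M=(1-M)\sum_{w\text{ interior}}M_w,\]
so $\det(1-M)$ divides $\det(1-\mathcal M)$.

Write $\mathcal M=\mathcal M_0+\mathcal E$, with $\mathcal M_0=\sum_{w\in\W_n^+}M_w$. For large $T$, no orbit stays in the microsupport of $M$ for $T$ steps before and after visiting $\supp(1-\sum\chi_\la)$. Hence $G\mathcal EG'$ is negligible for $G,G'\in\{\mathcal M_0,\mathcal E\}$. In particular, $1-\mathcal E$ and $1-\mathcal E\mathcal M_0$ have inverses of norm $O(h^{-C})$. Expanding the product, we get
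\[1-\mathcal M=(1-\mathcal E)(1-\mathcal M_0-\mathcal R)(1-\mathcal E\mathcal M_0),\]
where $\mathcal R$ is holomorphic, trace class and negligible. It remains to count the zeros of $\det(1-\mathcal M_0-\mathcal R)$.

\subsection{The propagator along a word}
Let $\mathcal B_\la$ be a unitary operator quantizing the affine chart of $\la$, and let $\mathcal F_h$ be the unitary Fourier transform. If $w\in\W_n^+$ has length $j$, then, up to a negligible term,
\[M_w=MA'_{w_j}\mathcal B_{w_j}^*\ \widetilde M_w\ \mathcal F_h\mathcal B_{w_1}A'_{w_1},\qquad\widetilde M_w=\mathcal B_{w_j}A_{w_j}M\cdots MA_{w_1}\mathcal B_{w_1}^*\mathcal F_h^{-1}.\]
The next lemma is a variant of the iteration of Lagrangian states in \cite[\S4]{NZ}.

\begin{lem}\label{lem:WKB}
Up to a negligible operator, $\widetilde M_w$ has kernel $h^{-1/2}e^{i\psi_w(q,p)/h}a_w(q,p)$. The function $a_w$ is supported in a fixed compact subset of $\mathsf I^2$, and for all $l$ and $\eps>0$,
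\[\|a_w\|_{C^l}\le C_{l,\eps}h^{-\eps}J_w^{-1/2}e^{-T_w\im z}.\]
\end{lem}
\begin{proof}
For a single letter, the kernel has this form with phase $qp$. Each further letter applies an operator with kernel $(2\pi h)^{-1}\int e^{i(\psi_{\la\lb}(q,p')-q'p')/h}a_{\la\lb}(q,p')\,dp'$, where $a_{\la\lb}\in S_{0^+}$ is supported in $\mathsf I^2$. The phases are bounded in $C^\infty$ modulo constants, and their critical points are uniformly nondegenerate. By stationary phase in $(q',p')$, the amplitude $a$ is therefore replaced by $Sa+Ea$, where
\[Sa(q,p)=b(q,p)\,a(g(q,p),p),\qquad\|Ea\|_{C^l}\le C_lh^{1/2}\|a\|_{C^{l+5}} .\]
Here $g$ is the previous position on the orbit, $b\in S_{0^+}$, and $|b|\le|\partial_qg|^{1/2}e^{-t_{ret}\im z}(1+h^{1/2})$.

Compositions of the maps $g$ are bounded in $C^\infty$, and $l$ derivatives fall on at most $l$ factors $b$. So the product of the operators $S$ along a subword $v$ has norm $O(h^{-\eps}J_v^{-1/2}e^{-T_v\im z})$ on $C^l$. Now expand the product of the $O(n)$ operators $S+E$. The terms with fewer than $N$ factors $E$ define $a_w$ and obey the stated bound. Group the other terms according to the position of the $N$-th factor $E$, and bound the later evolution on $L^2$ by $h^{-C}$. Their sum is $O(h^{N/2-C})$, which is negligible for large $N$.
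\end{proof}

\subsection{Reduction to a matrix}
For $w\in\W_n^+$, choose a past $y_w$ and a future $x_w$ in $[w]$. The gradient of $\psi_w(q,p)-U_{y_w}(q)-V_{x_w}(p)$ is $O(J_w^{-1})=O(h)$. Its higher derivatives are bounded, hence $O(h^{1-\eps})$ for every $\eps>0$, by interpolation.

Let $\chi\in C_c^\infty(\mathsf I)$ be such that $\chi(q)\chi(p)=1$ on the supports of the $a_w$. Multiply the exact kernel of $\widetilde M_w$ by $\chi(q)\chi(p)e^{-i(U_{y_w}(q)+V_{x_w}(p))/h}$, and expand it in the Fourier basis $e^{ijq+ilp}$. By Lemma \ref{lem:WKB}, the coefficients are $O(h^{-\eps}e^{-T_w\im z})$, and the modes outside $|j|,|l|\le h^{-\eps}$ have a negligible sum. Thus $\mathcal M_0+\mathcal R=\mathbf{UCV}+\mathcal R'$, where $\mathcal R'$ is negligible, all factors are holomorphic, and
\begin{itemize}
\item $\mathbf C$ is the matrix of these coefficients, which is block diagonal in $w$;
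\item the column $(w,j)$ of $\mathbf U$ is $MA'_\la\mathcal B_\la^*(\chi e^{ijq}e^{iU_{y_w}/h})$, where $\la$ is the last letter of $w$;
\item the row $(w,l)$ of $\mathbf V$ is $f\mapsto\int\chi e^{ilp}e^{iV_{x_w}/h}\mathcal F_h\mathcal B_\lb A'_\lb f\,dp$, where $\lb$ is the first letter of $w$.
\end{itemize}
The entry $((w',l),(w,j))$ of $\mathbf{VU}$ is negligible unless $ww'$ is admissible. In that case it is an oscillatory integral with phase \eqref{eq:phase}, equal to
\[h^{1/2}e^{i\Phi(y_w,x_{w'})/h}g_{jl}(y_w,x_{w'})\]
up to a negligible term. The map $x\mapsto V_x'$ is Lipschitz with values in $C^0$. By interpolation, it is $\alpha$-H\"older with values in every $C^l$. The stationary phase expansion then shows that $g_{jl}(y,\cdot)$ has $\alpha$-H\"older norm $O(h^{-C\eps})$, uniformly in $y$.

Let $\mathbf m$ be the diagonal matrix with entries $\mu[w]^{1/2}$, and put
\[B(z)=(\mathbf m^{-1}\mathbf C\mathbf m^{-1})\ \big(\mathbf m\mathbf V(1-\mathcal R')^{-1}\mathbf U\mathbf m\big).\]
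Then $\det(1-\mathcal M_0-\mathcal R)$ and $\det(1-B)$ have the same zeros. For $\im z\ge-\gamma$, the first factor of $B$ has norm $O(h^{-s(\gamma)-C\eps})$.

The measures $\nu^-=\sum\mu[w]\delta_{y_w}$ and $\nu^+=\sum\mu[w]\delta_{x_w}$ satisfy \eqref{eq:nu}, because two suffixes of a past with comparable Jacobians differ by boundedly many letters. Apply \eqref{eq:expand} to $g_{jl}$ and sum over $j,l$. For $k\ge1$ and $\im z\ge-\gamma$, we obtain
\begin{equation}\label{eq:B}
\cN(B(z))\le Ch^{-k(2s(\gamma)-1)-C\eps}\,\cN(\mathcal K_h)+O(h).
\end{equation}
For $k\le1$ we use the inequality $\tr(BB^*)^k\le\sum_i(BB^*)_{ii}^k$. A row of $B$ indexed by $w$ has squared norm $O(h^{1-2s(\gamma)-C\eps}\mu[w])$. By \eqref{eq:kappa}, the bound \eqref{eq:B} then holds with $h^\kappa$ in place of $\cN(\mathcal K_h)$.

\subsection{Application of Jensen's formula}
Fix an integer $l\ge2k$ and let $f=\det(1-B^l)$, which is a multiple of $\det(1-B)$. Since $\log(1+x^l)\le Cx^{2k}$ for $x\geq0$, Weyl's inequality gives $\log|f|\le C\cN(B)$. At $z_0=iR/2$ we have $\|B(z_0)\|\le h^{cR-C}$, so $\log|f(z_0)|=O(h)$ for large $R$. Apply Jensen's formula in $\{|\re z|<2,\ -\gamma<\im z<R\}$, after mapping this domain to the disk with $z_0$ sent to $0$. For $\gamma'<\gamma$, it gives
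\[\mathfrak n(h,\gamma')\le C\sup_z\cN(B(z))+O(h).\]
The terms $O(h)$ can be dropped, because $\mathfrak n$ is an integer. The first claim of Theorem \ref{thm:main} follows from \eqref{eq:kappa}, \eqref{eq:B}, Proposition \ref{prop:key} and the continuity of $e_k$.

For the second claim take $k=2$, so that $0\le\kappa\le d_H<1$. The measures $\nu^\pm$ are the same for all integers $j=1/h$ in $[e^n,e^{n+1})$. For the restriction of $\mathcal K_{1/j}$ to $[\la]\times[\lb]$, the quantity $\cN$ is the integral of $e^{ij\square\Phi}$ over all quadruples. Also $|\square\Phi|\le1$, as the squares are small. By Lemma \ref{lem:area} and \eqref{eq:kappa}, the average of this integral over $j$ is at most
\[C\sum_{t,t'\le n}e^{-\kappa(t+t')}\min(1,e^{t+t'-n})\le Cn^2e^{-\kappa n}.\]
Inserting this in \eqref{eq:B} completes the proof.\qed

\section{Equidistribution of the unstable Jacobian}\label{sec:equi}
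\subsection{Factorization into blocks}
Let $\Theta(y,x)$ be real and defined on a product of unions of one-letter cylinders. Let $\nu^\pm$ and $\mathsf m$ be measures on $\Sigma^\pm$; cylinders with $\mathsf m$-measure zero are discarded. Let $\chi$ be a bounded function of $(y,x|_t)$. For a word $u$, define $P^\chi_{t,u}:L^2([u],\nu^-)\to\ell^2(\W_t^+)$ by the kernel
\[\big(\mathsf m[v]/\mathsf m[u]\big)^{1/2}e^{i\Theta(y,\bar v)}\chi(y,v).\]
Fix levels $t\le t'$ and $r\le r'$. For $u\in\W_r^-$ and $v\in\W_t^+$, the \emph{block} $Q_{u,v}$ is the matrix
\[Q_{u,v}(v',u')=\Big(\frac{\mathsf m[v']\,\mathsf m[u']}{\mathsf m[v]\,\mathsf m[u]}\Big)^{1/2}e^{i\Theta(\bar u',\bar v')},\]
whose rows are the words $v'=va\in\W^+_{t'}$ and whose columns are the words $u'=bu\in\W^-_{r'}$. We allow $t'=\infty$. The rows of $P^\chi_{\infty,u}$ and of $Q_{u,v}$ are then the points of $(\Sigma^+,\nu^+)$, and the weight attached to the row is omitted.

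\begin{lem}\label{lem:fact}
Suppose that $|\square\Theta(yu',y'u';vx,vx')|\le\vartheta\,d(y,y')^\alpha d(x,x')^\alpha$ for all $u'\in\W^-_{r'}$ and $v\in\W^+_t$. Then
\[P^\chi_{t',u}=\sum_jc_j\,D_j'\Big(\bigoplus_vQ_{u,v}\Big)D_j\Big(\bigoplus_{u'}P^\chi_{t,u'}\Big)D_j'',\qquad\sum_j|c_j|\le1+C\vartheta(1+\vartheta).\]
Here $D_j',D_j,D_j''$ are multiplications by functions of $v'$, $(u',v)$ and $y$ respectively, all bounded by $1$.
\end{lem}
\begin{proof}
On $[u']\times[v]$ we have
\[\Theta(y,x)=\Theta(\bar u',x)-\Theta(\bar u',\bar v)+\Theta(y,\bar v)+\square\Theta(y,\bar u';x,\bar v).\]
The first three terms give the three middle factors. Apply \eqref{eq:expand} to $e^{i\square\Theta}-1$ in each variable in turn. This writes it as $\sum_{a,b}c_{ab}(u',v)\one_{[va]}(x)\one_{[bu']}(y)$, with $|c_{ab}|\le C\vartheta(1+\vartheta)J_a^{-\alpha}J_b^{-\alpha}$.
\end{proof}

\subsection{A weak uncertainty principle}
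We assume uniform nonlinearity from here to the end of Section \ref{sec:key}. Fix an integer $D$, a number $c_0\in(0,1/2)$ and probability measures $\nu^\pm$ on $\Sigma^\pm$. A point $x$ \emph{branches at level $t$} if no cylinder of level $t+D$ inside $[x|_t]$ carries more than a fraction $1-c_0$ of $\nu^\pm[x|_t]$.

\begin{lem}\label{lem:weak}
Let $E^\pm$ be the set of points which branch at all but at most $\frac1{10}\log|\xi|$ of the levels in $[0,\log|\xi|]$. The kernel $e^{i\xi\Psi}$, restricted to the admissible pairs in $E^-\times E^+$, has norm at most $C|\xi|^{-c_1}$ from $L^2(\nu^-)$ to $L^2(\nu^+)$. The constants $C,c_1>0$ depend only on $F$, $D$ and $c_0$.
\end{lem}
\begin{proof}
We may take $|\xi|$ large and restrict to a product $[\la]\times[\lb]$. Use $\Theta=\xi\Psi$ and $\mathsf m=\nu^\pm$. Choose $n\sim\log|\xi|$ so that $|\xi|n^\varsigma e^{-n}$ is comparable to a small fixed constant. Let $G\ge D$ be a large integer, and consider the blocks with $r=n-t$, $t'=t+G$ and $r'=r+G$. By \eqref{eq:NL}, Lemma \ref{lem:fact} applies with $\vartheta\le Ce^{-G}$.

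We have $\|Q_{u,v}\|^4\le\E\cos(\xi\square\Psi)$, where two rows and two columns are drawn independently according to their weights. By \eqref{eq:NL}, $|\xi\square\Psi|\le1$ on the block. Moreover $|\xi\square\Psi|\ge c(D)$ if the two rows differ at level $t+D$ and the two columns differ at level $r+D$. Let $\mathrm{br}\in\{0,1\}$ indicate branching. It follows that, for some $\varrho=\varrho(D,c_0)<1$,
\[\varrho^{\,1-\mathrm{br}(u)-\mathrm{br}(v)}\|Q_{u,v}\|\le1 .\]
Fix a residue modulo $G$, and iterate Lemma \ref{lem:fact} over the $N\sim n/G$ levels $t\le n$ in this residue. The initial operators have norm at most $1$, and a last step with $t'=\infty$ costs a constant. So the kernel
\[e^{i\xi\Psi(y,x)}\prod_t\varrho^{\,1-\mathrm{br}(y|_{n-t})-\mathrm{br}(x|_t)}\]
has norm at most $C_G(1+Ce^{-G})^N$.

Call the residue favourable to $x$, or to $y$, if that point branches at two thirds or more of the $N$ levels involved. On such points the product above is $\varrho^{-N/3}f(x)g(y)$ with $f,g\ge1$. The kernel $e^{i\xi\Psi}$ restricted to them therefore has norm at most $C_G(\varrho^{1/3}(1+Ce^{-G}))^N$. For large $G$, this is $O(|\xi|^{-c_1})$.

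More than half of the residues are favourable to each point of $E^\pm$. Split $E^+$ and $E^-$ into $2^G$ classes according to the set of favourable residues. Any two classes share such a residue, which proves the lemma.
\end{proof}

\subsection{Few trajectories stay in small sets}
Given $m_0$, $L$ and a positive multiple $n$ of $2^Lm_0$, let $\mathcal D$ be the family of intervals $[jm,(j+1)m)\subset[0,n)$ with $m\in\{m_0,2m_0,4m_0,\dots,2^Lm_0\}$. We call these \emph{$m$-intervals}.

\begin{prop}\label{prop:equi}
Let $A_0\in\N$, $\eta,\eps\in(0,1)$ and $\tau=\eps^2/128$. For every large $m_0$ there is $L$ with the following property, for all $n$ as above and all pasts $\by$.

Suppose that each $[t,t+m)\in\mathcal D$ is declared good or bad for each word $v\in\W_t^+$ following $\by$. Suppose that, among the bad $v$ for which the last $A_0m$ letters of $\by v$ are prescribed, the numbers $\ell(\by;v)$ are covered by $e^{(1-\eta)m}$ intervals of length $e^{-m}$. Then there are at most $e^{\eps n}$ words $x|_n$ for which the union of the good intervals has length less than $\tau n$.
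\end{prop}
\begin{proof}
Fix a large $m_0$ and suppose that there is a counterexample for every $L$. The sequence of lengths of the words $x|_{jm_0}$ takes at most $(Cm_0)^{n/m_0}\le e^{\eps n/2}$ values. So we can find $e^{\eps n/2}$ offending words for which this sequence is the same. Let $x$ be uniformly distributed among them.

For $I=[t,t')$ with endpoints in $m_0\mathbb Z$, define $x_I$ by $x|_{t'}=x|_tx_I$. Let $\imath(I)=-\log\mathbb P(x_I)$ be its information, whose mean is the entropy $H(x_I)$. We write $\langle\cdot\rangle$ for the expectation over $x$ and over a uniform $t\in[0,n)$, followed by the limit $L\to\infty$ along a fixed ultrafilter. The scales $D\le m\le m'$ below belong to $\{2^jm_0\}$. For two probability laws with relative entropy $\mathrm{KL}$, we use the standard inequalities
\begin{equation}\label{eq:KL}
\E_{\mathbb P}\big|\log(\mathbb P/\mathbb P')\big|\le\mathrm{KL}+2,\qquad\mathbb P(\mathcal G)\le\frac{\mathrm{KL}+1}{-\log\mathbb P'(\mathcal G)} .
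\end{equation}

\head{Step 1: the information density stabilizes.}
Let $f_m(t)=\imath(I)/m$, where $I$ is the $m$-interval containing $t$. Since $x_I$ takes at most $Ce^m$ values, $\langle f_m^2\rangle\le2$. By subadditivity, $\mathsf h_m=\langle f_m\rangle$ decreases to a limit $\mathsf h\ge\eps/2$. Subadditivity also shows that the intervals of a given length $jm$, starting at multiples of $m$, have mean entropy at least $jm\mathsf h$.

Let $\mathbb A_m$ denote averaging in $t$ over $m$-intervals. Compare the law of $x_I$ with the product of the laws of its subwords on $D$-intervals. By \eqref{eq:KL},
\[\langle|f_m-\mathbb A_mf_D|\rangle\le\mathsf h_D-\mathsf h+2/m .\]
The $\mathbb A_m$ are decreasing orthogonal projections, so $\mathbb A_mf_D$ is a Cauchy sequence in $m$ for each $D$. Hence
\begin{equation}\label{eq:cauchy}
\sup_{m'\ge D}\langle|f_{m'}-f_D|\rangle\longrightarrow0\qquad(D\to\infty).
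\end{equation}
By the Cauchy--Schwarz inequality, the event $\mathcal H=\{f_{m'}(t)\ge\eps/4\}$ satisfies $\langle\one_{\mathcal H}\rangle\ge4\tau$.

\head{Step 2: many subwords branch.}
Let $m_1=A_1m$. We take the integer $A_1\geq2$ so large that, for $|I|=m_1$, the word $x_I$ has at least $A_0m$ letters and $\theta^{|x_I|}\le e^{-2m}$. Let $t_m$ be the left endpoint of the $m$-interval containing $t$. Let $B_0,\dots,B_N$ be the words $x_I$ on the $N+1$ consecutive intervals of length $m_1$ which end at $t_m$.

Complete $B_i$ to a future and to a past, and equip each with its own law. Call $B_i$ \emph{rich} if both points branch, with parameters $(3D,c_0)$, at all but at most $\eta m/20$ of the levels in $[0,m]$. We claim that for small $c_0$ and large $D$, for all $N$ and all large $m$,
\begin{equation}\label{eq:rich}
\big\langle\one\{\text{at least }9N/10\text{ of }B_1,\dots,B_N\text{ are rich}\}\big\rangle\ge3\tau .
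\end{equation}

For a $D$-interval $I'$ inside the interval of $B_i$, let $\imath'(I')$ be the information of $x_{I'}$ conditional on the part of $B_i$ to its left. The means of $\imath(I')-\imath'(I')$ add up to $\sum H(x_{I'})-H(B_i)$. By \eqref{eq:KL}, the average of $|\imath(I')-\imath'(I')|/D$ is therefore at most $\mathsf h_D-\mathsf h+2/D$. If $m'\gg Nm_1$, then $I'$ and $t$ lie in the same $m'$-interval, except for a proportion of $t$ which tends to $0$ as $m'\to\infty$. With \eqref{eq:cauchy}, we see that the mean proportion of the $I'$ for which $\imath'(I')\le1$ and $\mathcal H$ holds is $o(1)$ as $D\to\infty$. This is uniform in $i$, $N$ and $m$, once $m'$ is large.

Suppose that the future $\bar B_i$ does not branch at a level $r\le m$. Outside an event of probability at most $c_0$, it lies in the heavy cylinder of level $r+3D$. In that case $\imath'(I')\le1$ for a $D$-interval $I'$ lying between the levels $r$ and $r+3D$. So the mean number of nonbranching levels on $\mathcal H$ is $O((c_0+o(1))m_1)$. The same holds for the past $\bar B_i$, by conditioning on the right. By Markov's inequality, we can choose $c_0$ and $D$ so that $\langle\one_{\mathcal H}\one\{B_i\text{ is not rich}\}\rangle\le\tau/10$ for each $i$. A second use of Markov's inequality gives \eqref{eq:rich}.

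We now fix $c_0$ and $D$, then the exponent $c_1$ of Lemma \ref{lem:weak}, and then $N\ge\max(10,4/c_1)$.

\head{Step 3: approximate independence.}
Put $T=Nm_1$. For a multiple $s$ of $m$, let
\[Z_s=\big(\lfloor e^{2m}\ell(\by;x|_s)\rfloor,\ x_{[s-m_1,s)}\big).\]
Since $\ell(\by;x|_s)=s+O(1)$, we have $H(Z_s)\le Cm_1$. By \eqref{eq:holder}, $Z_s$ and $x_{[s,s')}$ determine $Z_{s'}$ up to boundedly many possibilities. The chain rule gives, for every $K$,
\[H(x_{[s,s+KT)})\le Cm_1+\sum_{j<K}\Big(H\big(x_{[s+jT,s+(j+1)T)}\,\big|\,Z_{s+jT}\big)+C\Big).\]
Average over $s$, divide by $K$ and let $K\to\infty$. With $Z=Z_{t_m-T}$, this shows that $\langle H(B_1,\dots,B_N\mid Z)\rangle\ge T\mathsf h-C$. On the other hand, $\langle\sum_{i\ge1}H(B_i)\rangle\le T\mathsf h_m$. Let $\mathbb P$ be the law of $(Z,B_1,\dots,B_N)$ and $\mathbb P'$ the product of its $N+1$ marginals. Then
\begin{equation}\label{eq:indep}
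\langle\mathrm{KL}\rangle\le T(\mathsf h_m-\mathsf h)+C=o(m)\qquad(m\to\infty).
\end{equation}

\head{Step 4: the independent model.}
Write $Z=(\zeta,B_0)$ and put
\[S=e^{-2m}\zeta+\sum_{i=1}^N\big(\Psi(\bar B_{i-1},\bar B_i)+\ell_*(B_i)\big).\]
By \eqref{eq:holder} and \eqref{eq:Psi}, $S=\ell(\by;x|_{t_m})+O(Ne^{-2m})$ under $\mathbb P$. So if $[t_m,t_m+m)$ is bad, $S$ belongs to a set $E(B_N)$ made of $3e^{(1-\eta)m}$ intervals of length $e^{-m}$. Let $\mathcal G$ be the event that $B_0\cdots B_N$ is admissible, that at least $9N/10$ of $B_1,\dots,B_N$ are rich, and that $S\in E(B_N)$.

To estimate $\mathbb P'(\mathcal G)$, condition on $Z$ and $B_N$. Let $\phi(\xi)$ be the integral of $e^{i\xi S}$ over the admissible sequences with a prescribed set of rich indices, of size at least $9N/10$. It is a matrix coefficient of a product of operators with kernels $e^{i\xi\Psi}$ and of multiplications, all of norm at most $1$. At least $N/2$ of these operators join two rich words. By Lemma \ref{lem:weak}, $|\phi(\xi)|\le C_N|\xi|^{-2}$ for $e^{\eta m/2}\le|\xi|\le e^m$.

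Majorize $\one_{E(B_N)}$ by a sum of Fej\'er kernels, with spectrum in $[-e^m,e^m]$ and total integral $O(e^{-\eta m})$. Summing over the sets of rich indices, we obtain
\[\mathbb P'(\mathcal G)\le C_Ne^{-\eta m}\sup\int_{|\xi|\le e^m}|\phi(\xi)|\,d\xi\le C_Ne^{-\eta m/2}.\]
By \eqref{eq:KL} and \eqref{eq:indep}, $\langle\one_{\mathcal G}\rangle\le\tau$ for large $m$. By \eqref{eq:rich}, the $m$-interval containing $t$ is then good with mean frequency at least $2\tau$. This contradicts the choice of $x$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}
Fix $k>1$. For an operator $K$ defined on an $L^2$ space and a measure $\omega$ on the underlying set, we write
\[K\prec\omega\quad\text{if}\quad\cN(K\one_U)\le\omega(U)\ \text{ for every measurable set }U.\]
This relation is preserved when $K$ is multiplied on either side by a function bounded by $1$. We denote the total mass of $\omega$ by $|\omega|$.

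\subsection{A matrix inequality}
Let $\omega>0$ be a weight on a finite set $\mathcal U$, and put $\Lambda=2+\log_2(|\omega|/\min\omega)$. Suppose that each $U\subset\mathcal U$ carries a function $g_U\ge0$ with $\sum_Ug_U\le\omega(U)$. Set $U_0=\mathcal U$ and $U_{j+1}=\{u\in U_j:g_{U_j}(u)>2\omega(u)\}$. The weight halves at each step, so
\begin{equation}\label{eq:halving}
U_j=\emptyset\ \text{ for some }j\le\Lambda,\qquad g_{U_j}\le2\omega\ \text{ on }U_j\setminus U_{j+1}.
\end{equation}

\begin{lem}\label{lem:matrix}
Let $\mathcal U,\mathcal V$ be finite sets, each partitioned into classes $\mathsf c$. Let $Q=\bigoplus_{v\in\mathcal V}Q_v$, with $Q_v$ defined on $\ell^2(\mathcal U)$, and $P=\bigoplus_{u\in\mathcal U}P_u$, with $P_u$ taking values in $\ell^2(\mathcal V)$. Let $D$ be a random unimodular function on $\mathcal U\times\mathcal V$, and let $0<\delta\le1$. Assume that
\begin{itemize}
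\item[(a)] $Q_v\prec\omega$ and $\cN(P_u)\le W_u$;
\item[(b)] $\sum_{\mathsf c}\cN(Q_v\one_{U\cap\mathsf c})\le\delta\omega(U)$ for all $U$, and $\sum_{\mathsf c}\cN(\one_{\mathsf c}P_u)\le\delta W_u$;
\item[(c)] $|\E\,D(u,v')D(u',v)\overline{D(u,v)D(u',v')}|\le\delta$ whenever $u,u'$ are in different classes and $v,v'$ are in different classes.
\end{itemize}
Then $\E\,\cN(QDP)\le C\Lambda^{2k}\delta^{c}\sum_u\omega(u)W_u$, where $C,c>0$ depend only on $k$.
\end{lem}

With trivial partitions and $\delta=1$, only (a) is needed. In that case $D$ can be any function bounded by $1$, since it can be absorbed into $P$.

\begin{proof}
We begin with two facts about nonnegative matrices $A,B$. Put $S_2=\tr A^kB^k$ and $S_4=\tr(A^{k/2}B^{k/2})^2$. The first fact is a form of the Araki--Lieb--Thirring inequality:
\begin{equation}\label{eq:ALT}
\cN(A^{1/2}B^{1/2})\le S_2^{1-b}S_4^{\,b},\qquad b=\min(1,k-1).
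\end{equation}
It follows by complex interpolation \cite{Si} for $z\mapsto A^zB^z$, with the Schatten index $k/\re z$. Indeed, the norms on the lines $\re z=0$, $k/4$ and $k/2$ are at most $1$, $S_4^{1/4}$ and $S_2^{1/2}$.

For the second fact, let $\pi A$ be the block diagonal part of $A$ for a partition into classes, and let $\delta_1=\delta^{1/k}$. Then
\begin{equation}\label{eq:pinch}
\tr A^k\le W,\quad\tr(\pi A)^k\le\delta W\quad\Longrightarrow\quad\tr\big(\pi(A^{k/2})\big)^2\le\delta_1W .
\end{equation}
To see this, diagonalize $\pi(A^{k/2})$ in a basis $(e_i)$ adapted to the classes. Put $a_i=\langle Ae_i,e_i\rangle^k$ and $b_i=\langle A^ke_i,e_i\rangle$, so that $\sum a_i\le\delta W$ and $\sum b_i\le W$. By H\"older's inequality for the spectral measure, $\langle A^{k/2}e_i,e_i\rangle^2$ is at most $a_i$ if $k\le2$, and at most $a_i^{1/(k-1)}b_i^{(k-2)/(k-1)}$ if $k\ge2$. Summing over $i$, with H\"older's inequality again, gives \eqref{eq:pinch}.

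For each $v$, put $A_U=\one_UQ_v^*Q_v\one_U$. By (a), (b) and \eqref{eq:pinch}, we can apply \eqref{eq:halving} to
\[g_U(u)=\tfrac12A_U^k(u,u)+\tfrac12\delta_1^{-1}\big(\pi(A_U^{k/2})\big)^2(u,u).\]
This gives sets $U_j(v)$ and a decomposition $Q=\sum_jQ^jE_j$ with at most $\Lambda$ terms. Here $Q^j_v=Q_v\one_{U_j(v)}$, and $E_j$ is the indicator of $\{(u,v):u\in U_j(v)\setminus U_{j+1}(v)\}$.

Fix $j$, and put $\mathcal A_v=(Q_v^{j*}Q^j_v)^{k/2}$ and $\bigoplus_u\mathcal B_u=(E_jPP^*E_j)^{k/2}$. The row $v$ of $\mathcal B_u$ vanishes unless $E_j(u,v)=1$, and in that case
\[\mathcal A_v^2(u,u)\le4\omega(u),\qquad(\pi\mathcal A_v)^2(u,u)\le4\delta_1\omega(u).\]
By \eqref{eq:pinch}, we also have $\tr\mathcal B_u^2\le W_u$ and $\tr(\pi\mathcal B_u)^2\le\delta_1W_u$. Apply \eqref{eq:ALT} to $A=Q^{j*}Q^j$ and $B=DE_jPP^*E_jD^*$. With $\Omega=\sum\omega(u)W_u$, we find
\[S_2=\sum_{u,v}\mathcal A_v^2(u,u)\,\mathcal B_u^2(v,v)\le4\Omega .\]
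Next, $S_4$ is the sum of $\mathcal A_v(u,u')\mathcal B_{u'}(v,v')\mathcal A_{v'}(u',u)\mathcal B_u(v',v)$ times the random product in (c). Let $\epsilon(u,u',v,v')$ be the modulus of the mean of that product. By the symmetry $(u,v)\leftrightarrow(u',v')$ and the inequality $2|ab|\le|a|^2+|b|^2$,
\[\E S_4\le\sum_{u,u',v,v'}\epsilon(u,u',v,v')\,|\mathcal A_v(u,u')|^2|\mathcal B_u(v,v')|^2\le4(\delta_1+\delta_1+\delta)\Omega .\]
The three terms come from $u,u'$ in the same class, from $v,v'$ in the same class, and from the remaining quadruples. We conclude with Jensen's inequality and the triangle inequality in $j$.
\end{proof}

\subsection{Linear models}
For a past $\by$ and a future $\bx$, let $K_{\xi,\by,\bx}:L^2(\Sigma^-,\mu)\to L^2(\Sigma^+,\mu)$ have kernel
\[e^{i\xi X_\by(x)Y_\bx(y)}\]
when $\by x$ and $y\bx$ are admissible, and $0$ otherwise. We call it a \emph{model of level $m$} if $|\xi|\asymp e^m$. We shall use two properties of models.

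\emph{Rescaling.} By \eqref{eq:affine}, the restriction of $K_{\xi,\by,\bx}$ to $[u]\times[v]$ is $(\mu[u]\mu[v])^{1/2}K_{\xi',\by v,u\bx}$, up to multiplication on both sides by bounded functions. Here
\begin{equation}\label{eq:freq}
|\xi'|=|\xi|\,e^{-\ell(\by;v)}c(u,\bx),\qquad c(u,\bx)\asymp J_u^{-1}.
\end{equation}

\emph{Stability.} Suppose that we add to a phase boundedly many terms $f(x)g(y)$, with $f,g$ bounded. By the power series of the exponential, each $\cN(\one_VK\one_U)$ changes by at most a bounded factor. In a model of level $m$, we may thus change $\xi$ by $O(1)$ and $X,Y$ by $O(e^{-m})$. In particular we may \emph{sample} its rows or columns, by freezing $X$ or $Y$ on the cylinders of a partition into words $b$ with $J_b\asymp e^m$. Sampled columns are identified with the cylinders $[b]$.

\begin{prop}\label{prop:model}
There are measures $\omega_m$ on $\Sigma^-$, with $|\omega_m|\le e^{-\kappa m+o(m)}$, such that $K\prec\omega_m$ for all models $K$ of level $m$.
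\end{prop}

The constants in the relation $|\xi|\asymp e^m$ do not matter here, since we can add the measures of neighbouring levels. Let $\beta\le\kappa$ be the largest number for which the statement holds with $\beta$ in place of $\kappa$, and let $\omega_m$ be corresponding measures. The Hilbert--Schmidt bound gives $K\prec\mu$, so $\beta\ge0$. We may assume that $\omega_m\ge e^{-\kappa m}\mu$, so that $\Lambda=O(m)$ after sampling. In the next two subsections we assume that $\beta<\kappa$, and derive a contradiction.

\subsection{A gain on average over the frequency}
\begin{lem}\label{lem:gain}
There is $\eta\in(0,1)$ such that, for every large even $m$, there is a measure $\omega_m^\sharp\ge e^{-\kappa m}\mu$ with $|\omega^\sharp_m|\le e^{-(\beta+4\eta)m}$ and
\[\sum_{\xi\in\N,\ \xi\asymp e^m}\cN(K_{\xi,\by,\bx}\one_U)\le e^m\omega_m^\sharp(U)\qquad\text{for all }\by,\bx,U.\]
\end{lem}
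\begin{proof}
Put $m=2l$, $r=\lfloor l/4\rfloor$ and $\delta=e^{-\min(\kappa-\beta,1)r}$. For a measure $\omega$, let $\omega^u$ be its image under $y\mapsto yu$, restricted to admissible pasts. Define
\[\omega=\omega_l+C\delta^{-1}\Big(e^{-\kappa r}\omega_{l-r}+\sum_{u\in\W_r^-}\mu[u]^k\omega^u_{l-r}\Big).\]
By \eqref{eq:kappa}, $|\omega|\le e^{-\beta l+o(l)}$. By rescaling, every model $K$ of level $l$ satisfies
\begin{equation}\label{eq:spread}
K\prec\omega,\qquad\sum_{u\in\W_r^-}\cN(K\one_{U\cap[u]})\le\delta\omega(U),\qquad\sum_{v\in\W_r^+}\cN(\one_{[v]}K\one_U)\le\delta\omega(U).
\end{equation}

Let $\xi$ be uniformly distributed on $\lfloor e^l\rfloor$ consecutive integers, starting at $\xi_0\asymp e^m$. Put $u=y|_l$ and $v=x|_l$. Write $X_\by(x)=\bar X+X'$ and $Y_\bx(y)=\bar Y+Y'$, where $\bar X=X_\by(\bar v)$ and $\bar Y=Y_\bx(\bar u)$. Then $X',Y'=O(e^{-l})$ and
\[\xi XY=\xi_0X'\bar Y+\xi\bar X\bar Y+\xi_0\bar XY'+\big[(\xi-\xi_0)(X'\bar Y+\bar XY')+\xi X'Y'\big].\]
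By stability, we may drop the bracket. What remains is the kernel of $QDP$, where
\[Q_v(x,u)=\Big(\frac{\mu[u]}{\mu[v]}\Big)^{1/2}e^{i\xi_0X'\bar Y},\qquad D(u,v)=e^{i\xi\bar X\bar Y},\qquad P_u(v,y)=\Big(\frac{\mu[v]}{\mu[u]}\Big)^{1/2}e^{i\xi_0\bar XY'}.\]
After rescaling, $Q_v$ and $P_u$ are sampled models of level $l$, and they do not depend on $\xi$.

Take the cylinders of level $r$ as classes. By \eqref{eq:spread}, the operators $Q_v$ and $P_u\one_U$ satisfy (a) and (b) of Lemma \ref{lem:matrix}, with weight $C\omega[u]$ and $W_u=C\omega^u(U)$. The product in (c) is $e^{i\xi z}$, where $ce^{-2r}\le|z|\le1$ by \eqref{eq:affine}. Its mean is $O(e^{2r-l})$, hence at most $\delta$. The lemma gives
\[\E\,\cN(K_{\xi,\by,\bx}\one_U)\le Cl^{2k}\delta^c\sum_{u\in\W_l^-}\omega[u]\,\omega^u(U).\]
The right side is a measure in $U$, independent of $\xi_0,\by,\bx$, with mass at most $\delta^ce^{-\beta m+o(m)}$. It remains to sum over $\xi_0$, to add $e^{-\kappa m}\mu$, and to take $\eta$ small.
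\end{proof}

\subsection{From most frequencies to all of them}
Choose $A_0$ with $\theta^{A_0}\le e^{-1}$ in \eqref{eq:holder}, and $\eps\in(0,1)$ with $k\eps<\kappa-\beta$. Let $m_0$ be large and even, and let $\tau,L$ be given by Proposition \ref{prop:equi}. Consider $K=K_{\xi,\by,\bx}$ with $e^n\le|\xi|\le e^{n+1}$. Let $n'$ be the largest multiple of $2^Lm_0$ not exceeding $n$, and form the family $\mathcal D$ in $[0,n')$. We use Lemma \ref{lem:fact} with $\mathsf m=\nu^\pm=\mu$. To $[t,t+m)\in\mathcal D$ we attach the levels $t'=t+m$, $r=n-t'$ and $r'=n-t$, for which $\vartheta\le C$.

\head{Good and bad columns.}
By rescaling and stability, $\cN(Q_{u,v}\one_U)\le C\cN(Q_\zeta\one_U)$ for every set $U$ of columns. Here $Q_\zeta$ is the model $K_{\zeta,\by',u\bx}$, with columns sampled along the words $b$ such that $bu\in\W^-_{n-t}$. The integer $\zeta=\lfloor|\xi'|\rfloor\asymp e^m$ is given by \eqref{eq:freq}. The past $\by'$ is a fixed completion of the last $A_0m$ letters of $\by v$.

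Fix $u$ and $\by'$, and put $A_{U,\zeta}=\one_UQ_\zeta^*Q_\zeta\one_U$. By Lemma \ref{lem:gain}, we can apply \eqref{eq:halving} to $g_U(b)=e^{-m}\sum_\zeta A_{U,\zeta}^k(b,b)$, with weight $C\omega_m^\sharp[b]$. Call a column $b\in U_j\setminus U_{j+1}$ \emph{bad} for $\zeta$ if
\[A_{U_j,\zeta}^k(b,b)>e^{2\eta m}\omega_m^\sharp[b],\]
and \emph{good} otherwise. Each column is bad for at most $Ce^{(1-2\eta)m}$ values of $\zeta$. By Jensen's inequality, $\tr(\one_UA\one_U)^k\le\tr(\one_UA^k)$ for $A\ge0$. Summing over $j$, we get
\begin{equation}\label{eq:good}
Q_{u,v}\one_{\rm good}\prec Cm^{2k}e^{2\eta m}\omega_m^\sharp .
\end{equation}

Declare $[t,t+m)$ good for $(y,x)$ if $y|_{n-t}$ is a good column of the block indexed by $u=y|_{n-t-m}$ and $v=x|_t$. This depends only on $(y|_{n-t},x|_t)$. For fixed $y$, \eqref{eq:freq} shows that each value of $\zeta$ confines $\ell(\by;v)$ to an interval of length $O(e^{-m})$. So the hypothesis of Proposition \ref{prop:equi} holds for each fixed $y$.

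Let $\mathcal P(y,x)$ be the set of maximal good intervals. It takes at most $4^{n/m_0}$ values. Splitting the kernel accordingly, we write
\[K=K_{\rm exc}+\sum_{\mathcal P}K_{\mathcal P},\]
where the sum runs over the values $\mathcal P$ of total length at least $\tau n'$.

\head{The exceptional part.}
For each $y$, the kernel of $K_{\rm exc}$ is supported in at most $e^{\eps n}$ cylinders of level $n'$, by Proposition \ref{prop:equi}. Each has measure $O(e^{-\kappa n/k})$, by \eqref{eq:kappa}. The Hilbert--Schmidt bound gives
\begin{equation}\label{eq:exc}
K_{\rm exc}\prec Ce^{-(\kappa-k\eps)n}\mu .
\end{equation}

\head{The other parts.}
Complete $\mathcal P$ by $m_0$-intervals to a partition $0=t_0<\dots<t_N=n'$. The condition $\mathcal P(y,x)=\mathcal P$ says that the members of $\mathcal P$ are good, and that the intervals of $\mathcal D$ contained in none of them are bad. All these intervals start at points $t_j$. So the indicator of this condition is a product of indicators $\chi_j(y|_{n-t_j},x|_{t_j})$.

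Put $P_{j,u}=P_{t_j,u}^{\chi_0\cdots\chi_{j-1}}$ and $m=t_{j+1}-t_j$. Lemma \ref{lem:fact}, followed by Lemma \ref{lem:matrix} with $\delta=1$, gives for $u\in\W^-_{n-t_{j+1}}$
\begin{equation}\label{eq:chain}
\cN(P_{j+1,u}\one_U)\le Cm^{2k}\sum_{b:\ bu\in\W^-_{n-t_j}}\omega_{(j)}[b]\ \cN(P_{j,bu}\one_U).
\end{equation}
If $[t_j,t_{j+1})\in\mathcal P$, then $\chi_j$ vanishes on bad columns, and $\omega_{(j)}$ is the measure in \eqref{eq:good}. Otherwise $\omega_{(j)}=C\omega_{m_0}$.

At the start, $P_{0,u}\prec C\mu(\,\cdot\mid[u])$ by the Hilbert--Schmidt bound. At the end, $u$ takes boundedly many values, and Lemma \ref{lem:fact} with $t'=\infty$, $r'=r$ gives $\cN(K_{\mathcal P}\one_U)\le C\sum_u\cN(P_{N,u}\one_U)$. Iterating \eqref{eq:chain}, we obtain $K_{\mathcal P}\prec\omega_{\mathcal P}$ for a measure independent of $\xi,\by,\bx$, with
\[|\omega_{\mathcal P}|\le C\prod_jC(t_{j+1}-t_j)^{2k}|\omega_{(j)}|\le C\exp\big(-(\beta+2\eta\tau-o(1))n\big).\]
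Here $o(1)\to0$ as $m_0\to\infty$.

Summing over $\mathcal P$ costs a factor $4^{2kn/m_0}$. Since $\eta$ and $\tau$ do not depend on $m_0$, a large $m_0$ gives a total mass $O(e^{-(\beta+\eta\tau)n})$. Together with \eqref{eq:exc}, this contradicts the maximality of $\beta$. Proposition \ref{prop:model} is proved.\qed

\subsection{End of the proof}
Restrict $\mathcal K_h$ to a product $[\la]\times[\lb]$, and fix a large $m$. Apply Lemma \ref{lem:fact} with $\Theta=\Phi/h$, $\mathsf m=\mu$ and $\chi=1$, at the levels $t_j=jm\le n$, with $r'=n-t_j$. By Lemma \ref{lem:area}, $\vartheta\le C$. By the same lemma with $w=uv$, each block $Q_{u,v}$ is a sampled model of level $m$, up to bounded diagonal factors and an error $O(e^m\theta^{|uv|})$ in the phase. This error tends to $0$ with $h$, uniformly over the blocks.

Hence $Q_{u,v}\prec C(\omega_m+e^{-\kappa m}\mu)$ for small $h$, with $\omega_m$ as in Proposition \ref{prop:model}. We iterate \eqref{eq:chain}, using \eqref{eq:nu} for the first and last steps. This gives
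\[\cN(\mathcal K_h)\le C_m\big(Cm^{2k}e^{-\kappa m+o(m)}\big)^{n/m}.\]
For large $m$, the right side is $O(h^{\kappa-\eps})$.\qed

\section{Proof of the results in obstacle scattering}\label{sec:obs}
\subsection{Proof of Theorems \ref{thm:all} and \ref{thm:NL}}
By the no-eclipse condition, $F|_\T$ is coded by the sequences of obstacles with no immediate repetition, so it is mixing. We use the reduction of \cite[\S6]{NSZ}, with the amplitude identified in \cite[\S6.1]{Va23}. For any $R$ and $N_0$, it provides a family $M(z)$ as in \S\ref{sec:main}, associated with the billiard map. For small $h$, the zeros $z$ of $\det(1-M(z))$ correspond, with multiplicity, to the resonances $1/h+z$. Theorem \ref{thm:main} with $h=1/r$ gives all the counting bounds.

Since $s(k\gamma)\le d_H+k\gamma/\lambda_-$, we have $e_k(\gamma)\to-\infty$ as $k\to\infty$ when $\gamma<\gamma_*$. So $N(r,\gamma)=0$ for large $r$. Finally,
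\[s(2\gamma_*)\le s(\gamma_*)+\frac{\gamma_*}{\lambda_-}=1,\qquad\frac{\gamma_*}{\lambda_-}=s(\gamma_{cl})-s(\gamma_*)\ge\frac{\gamma_{cl}-\gamma_*}{\lambda_+},\]
which proves \eqref{eq:gap}.\qed

\subsection{Proof of Theorem \ref{thm:disks}}
We verify \eqref{eq:NL} with $\varsigma=1$.

\head{Step 1: a criterion.}
Describe a trajectory by the angles $\beta_0,\dots,\beta_N$ of its successive flights, and put $e(\beta)=(\cos\beta,\sin\beta)$. Let $\mathfrak h_i$ be the support function of the $i$-th obstacle hit. Trajectories are the critical points of
\[\sum_{i=1}^N\mathfrak h_i\big(e(\beta_i)-e(\beta_{i-1})\big)\]
with $\beta_0$ and $\beta_N$ fixed. The Hessian $H$ is the quadratic form $\sum L_i\dot\beta_i^2+\frac12\sum c_i(\dot\beta_{i-1}+\dot\beta_i)^2$. Here $L_i$ is the length of a flight, and $c_i$ is the radius of curvature times the cosine of the angle of incidence.

The matrix $H$ is uniformly diagonally dominant. By the implicit function theorem in $\ell^\infty$, a trapped segment therefore extends to a smooth family of trajectories parametrized by $(\beta_0,\beta_N)$, on a neighbourhood of size independent of $N$. Let $\mathcal L(\beta_0,\beta_N)$ be the critical value, write $\partial_0,\partial_N$ for the derivatives in these two variables, and put
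\[\Gamma=-\log|\partial_0\partial_N\mathcal L|=\log\det H-\sum_i\log\frac{c_i}2,\qquad\mathcal A=\frac{\partial_0\partial_N\Gamma}{\partial_0\partial_N\mathcal L}.\]
The entries of $H^{-1}$ decay exponentially, so $\Gamma$ is Lipschitz, uniformly in $N$. We claim that if $|\mathcal A|\asymp N$ on these families, then \eqref{eq:NL} holds with $\varsigma=1$.

Take four trapped orbits whose longest common central word $w$ is long. Remove a large fixed number of letters at both ends of $w$, so that the four remaining segments belong to one family. Changing the past changes $\beta_0$ by an amount $\asymp1$ and $\beta_N$ by $O(J_w^{-1})$. The symmetric statement holds for the future. Here we use that $d\beta$ does not vanish on the stable and unstable directions, because their wave fronts are curved.

These directions are Lipschitz on $\T$, and even of class $C^1$ \cite{Va22}. Hence $\varphi_u$ is Lipschitz, and the times outside the segment contribute $O(J_w^{-1})$ to $\Delta$. Moreover, $e^\Gamma$ is the modulus of the derivative of $\beta_N$ under a parallel translation of the first ray. Decomposing this translation along the stable and unstable directions gives
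\[\sum_{j<N}\varphi_u(F^j\rho)=\Gamma+g_-(\rho)+g_+(F^N\rho)+O(J_w^{-2}),\]
with Lipschitz functions $g_\pm$. These also contribute $O(J_w^{-1})$ to $\Delta$. Thus
\[\Delta=\pm\iint\mathcal A\ \partial_0\partial_N\mathcal L\ d\beta_0\,d\beta_N+O(J_w^{-1}),\]
where the integral is over a rectangle with sides $\asymp1$. Since $|\partial_0\partial_N\mathcal L|\asymp J_w^{-1}$, the claim follows.

\head{Step 2: disks.}
Normalize the largest radius to be $1$. Let $a_i$ be the radius of the $i$-th disk hit, and $D_i\ge8$ the distance from its centre to the next one. Measure $\beta_i$ from the line joining these two centres. Let $p_i$ be the signed distance from the $i$-th centre to the incident line. Then
\[\beta_i-\beta_{i-1}=2\arcsin(p_i/a_i)+\text{const},\qquad p_{i+1}-p_i=-D_i\sin\beta_i .\]
With $z_{2i}=(-1)^i\beta_i$ and $z_{2i-1}=(-1)^ip_i$, this becomes $z_{j+1}+z_{j-1}=f_j(z_j)$ for $0<j<2N$, where
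\begin{align*}
j=2i-1:&\quad f_j=2\arcsin(z/a_i)+\text{const},\quad f_j'=2/c_i\ge2,\quad f_j'''-3(f_j'')^2/f_j'=2/c_i^3;\\
j=2i:&\quad f_j=D_i\sin z,\quad|f_j''|\le2,\quad f_j'\ge\sqrt{60},\quad f_j'''=-f_j' .
\end{align*}
Let $\widehat H$ be the tridiagonal matrix with diagonal entries $f_j'$ and off-diagonal entries $-1$, and let $G=\widehat H^{-1}$. Then $e^\Gamma=|\partial z_1/\partial z_{2N}|^{-1}=\det\widehat H$. Put $u_j=\partial z_j/\partial z_{2N}$ and $s_j=\partial z_j/\partial z_0$. The formula for the inverse of a tridiagonal matrix gives
\[u_is_j\det\widehat H=G_{ij}\quad(i\le j),\qquad u_is_j\det\widehat H=G_{ii}G_{jj}/G_{ij}\quad(i\ge j).\]
The mixed derivative of $z_i$ is $v_i=-\sum_jG_{ij}f_j''u_js_j$. The mixed derivative of $\log\det\widehat H$ is
\[\sum_jG_{jj}(f_j'''u_js_j+f_j''v_j)-\sum_{i,j}G_{ij}^2f_i''f_j''u_is_j.\]
Put $g_j=f_j''G_{jj}$ and $r_{ij}=G_{ij}(G_{ii}G_{jj})^{-1/2}$. After symmetrizing in $i,j$, we obtain
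\begin{equation}\label{eq:A}
\pm\mathcal A=\sum_jf_j'''G_{jj}^2-\frac12\sum_{i,j}g_ig_jG_{ij}(3+r_{ij}^2).
\end{equation}

Bound each off-diagonal term of the form $\widehat H$ by $2|zz'|\le\epsilon z^2+z'^2/\epsilon$, with $z$ at the odd site. This shows that $\widehat H$ dominates the diagonal matrix with entries $(1-\epsilon)f_j'$ for odd $j$ and $f_j'-2/\epsilon$ for even $j$. Letting $\epsilon\to1$ gives $G_{jj}\le1/(f_j'-2)$ for even $j$. We also have $G_{jj}\ge1/f_j'$ for all $j$.

Let $\mathsf D$ be this diagonal matrix for $\epsilon=1/3$, so that $G\le\mathsf D^{-1}$. The matrix $(r_{ij}^2)$ is nonnegative with unit diagonal. By the Schur product theorem, $(G_{ij}r_{ij}^2)\le\mathsf D^{-1}$ too. Hence
\[\pm\mathcal A\ge\sum_jG_{jj}^2\big(f_j'''-2(f_j'')^2/\mathsf D_j\big).\]
An odd site contributes $2G_{jj}^2/c_i^3\ge1/(2c_i)\ge1/2$. An even site, with $x=f_j'\ge\sqrt{60}$, contributes at least
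\[-\frac{x+8/(x-6)}{(x-2)^2}\ge-0.38 .\]
Thus $|\mathcal A|\ge N/10$. The bound $|\mathcal A|\le CN$ follows from \eqref{eq:A}, since the $c_i$ are bounded below near $\T$.

\head{Step 3: perturbations.}
For general obstacles, differentiate $\Gamma=\log\det H-\sum\log(c_i/2)$ in the same way. This writes $\mathcal A$ as a sum over pairs of sites $(i,j)$. Each term is built from derivatives of order at most four of the support functions near these sites, from entries of $H^{-1}$, and from bounded ratios of neighbouring entries. As in \eqref{eq:A}, each term retains a factor $O(\theta^{|i-j|})$ coming from $H^{-1}$.

By diagonal dominance, the trajectory with a given itinerary, these entries and these ratios depend continuously on the obstacles, uniformly in $N$ and in the itinerary. So $\mathcal A/N$ changes by $o(1)$, uniformly, as the perturbation tends to $0$ in $C^4$. The estimate $|\mathcal A|\asymp N$ persists, and Step 1 applies.\qed

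\end{document}
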